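\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\forr}{\mathrm{forr}}
\newcommand{\FORR}{\mathrm{FORR}}
\newcommand{\RNOF}{\mathrm{R^{NOF}}}
\newcommand{\QNOF}{\mathrm{Q^{NOF}}}
\newcommand{\bx}{\mathbf{x}}

\title{A Lifting Theorem for Fourier Growth in\\ Interactive Number-on-Forehead Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

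\begin{document}
\maketitle

\begin{abstract}
Yang and Zhang lifted deterministic one-way two-party lower bounds to the Number-on-Forehead (NOF) model. They asked for versions that allow randomness and interaction, partly in order to separate quantum from classical NOF communication.

We prove a lifting theorem that allows both, for lower bounds based on \textit{Fourier growth}. We give an explicit gadget with $n$ bits on each of $k$ foreheads and, for fixed $k$, with $\Theta(n/\log^2 n)$ output bits. Averaged over this gadget, a randomized protocol of cost $c\le O((n/\log^2 n)^{1/(k-1)})$ has level-$\ell$ Fourier weight $O(c/\ell)^\ell$ for every $\ell$, just as a decision tree of depth $c$ does. The number of rounds is unrestricted.

As a consequence, we obtain explicit partial Boolean functions with $O(\log n)$ quantum communication whose randomized NOF complexity is $\Omega(n^{1/2-\varepsilon})$ for three players and $\Omega((n/\log^2 n)^{1/(k-1)})$ for $k\ge4$ players. The gap is exponential for every constant $k$ and superpolynomial for all $k=o(\log n/\log\log n)$. For interactive protocols, the best published separation was $O(\log n)$ vs.\ $\widetilde\Omega(n^{1/32})$ for three players, by Wang, Wu and Yang (arXiv 2026).

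The main tool is a lower bound method that strengthens discrepancy. For every even $m$, a protocol of cost $c$ has correlation at most $2^{c/m}\|\psi\|_{2m}$ with any function $\psi$, where $\|\cdot\|_{2m}$ is the box norm of order $2m$. The proof is short, and the inequality is false for quantum protocols.
\end{abstract}

\section{Introduction}

A lifting theorem turns a lower bound in a simple model into a lower bound for communication, by replacing the input with a gadget. For two parties, such theorems cover deterministic and randomized protocols with any number of rounds \cite{RM99,GPW20,CFKMP19}. Much less is known in the Number-on-Forehead (NOF) model \cite{CFL83}, where each of $k$ players sees all inputs but her own.

Yang and Zhang \cite{YZ25a} proved a lifting theorem for deterministic one-way NOF protocols. They proposed two extensions, each with an application in mind. The first was to general protocols, aiming at an optimal separation of randomized and deterministic communication. That separation has since been obtained \cite{Sep26}. The second was to randomized protocols, aiming at a separation of quantum and classical communication. Wang \cite{Wang26} has proved a randomized one-way lifting theorem, with a gadget whose length is exponential in the length of the two-party inputs.

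For protocols that are both randomized and interactive there is a basic obstacle. The standard tool is the discrepancy method \cite{BNS92} and its generalization \cite{LS09,CA08,She14}, and these also bound quantum protocols \cite{LSS09}. They therefore fail on every problem with a cheap quantum protocol. Most known separations avoid the obstacle by restricting interaction. Gavinsky and Pudl\'ak \cite{GP08} proved an $n^{\Omega(1/k^2)}$ bound for non-interactive protocols. Yang and Zhang proved $\Omega(n^{1/16})$ for simultaneous three-party protocols \cite{YZ25b} and $\Omega(n^{1/3}/2^{k/3})$ for one-way protocols \cite{YZ26}. All three results concern relations. Recently Wang, Wu and Yang \cite{WWY26} handled unrestricted interaction among three players. They proved an $\widetilde\Omega(n^{1/32})$ bound for a partial Boolean function, using regularity decompositions from \cite{KLM24,AFKLM24}. This leaves the following question.

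\begin{center}
\textit{Is there a general way to lift lower bounds that hold only classically\\ to interactive NOF protocols with many players?}
\end{center}

We give one. It applies to lower bounds proved by Fourier growth, the technique behind the optimal separation of quantum and randomized query complexity \cite{Tal20,BS21,SSW21}.

\subsection{Our Contribution}

Logarithms are base two. Each forehead holds an element of $\F=\F_{2^n}$, and $\Tr:\F\to\F_2$ is the trace. The gadget multiplies the first two inputs by the product of all the others, and then applies the two-party inner product gadget block by block.

\begin{definition}\label{def:gadget}
Let $k\ge3$, let $b=40\lceil\log n\rceil$, and let $N\le n/(b+1)$. Fix elements $\omega_{j,s}\in\F$, for $j\in[N]$ and $0\le s\le b$, that are linearly independent over $\F_2$. For $v\in\F$ write $[v]_{j,s}=\Tr(\omega_{j,s}v)$. Let $X=\F\times\F\times(\F\setminus\{0\})^{k-2}$. The gadget $g:X\to\{\pm1\}^N$ is
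\[
g(x)_j=(-1)^{[x_2z]_{j,0}\,+\,\sum_{s=1}^{b}[x_1z]_{j,s}[x_2z]_{j,s}},\qquad\text{where } z=x_3x_4\cdots x_k .
\]
For a partial function $f$ on $\{\pm1\}^N$, the lifted problem is $(f\circ g)(x)=f(g(x))$.
\end{definition}

The first player knows $x_2z$ and the second knows $x_1z$. So $f\circ g$ is no harder than the two-party composition of $f$ with inner product. The difficulty is to show that the other $k-2$ players, who see both $x_1$ and $x_2$, cannot help much.

\begin{definition}
Let $\acc(x)$ be the probability that a protocol accepts $x$. The \emph{fiber} of the protocol is the function $h:\{\pm1\}^N\to[0,1]$ given by $h(u)=\E[\acc(x)\mid g(x)=u]$, with $x$ uniform in $X$. Its \emph{level-$\ell$ Fourier weight} is $L_\ell(h)=\sum_{|S|=\ell}|\widehat h(S)|$.
\end{definition}

Fibers of two-party protocols for the XOR gadget were studied in \cite{GRT21,GSTW23}. A decision tree of depth $c$ has level-$\ell$ weight at most $\binom c\ell\le(ec/\ell)^\ell$. Our main theorem gives a bound of the same form for NOF protocols.

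\begin{theorem}\label{thm:main}
Let $k\ge3$ and $c\ge1$, and suppose that
\begin{equation}\label{eq:range}
b^2\cdot\max\left\{(8c)^{k-1},\;4^{k-1}N\right\}\le n .
\end{equation}
Then the fiber $h$ of every randomized $k$-party NOF protocol of cost at most $c$ satisfies
\[
L_\ell(h)\le\left(\frac{50c}{\ell}\right)^{\ell}\qquad\text{for all }1\le\ell\le N .
\]
\end{theorem}

The proof rests on an inequality that holds for every input space. For even $m$, the box norm $\|\psi\|_m$ is obtained by sampling $m$ values for each forehead, multiplying $\psi$ over the resulting grid of $m^k$ inputs, and taking the $m^k$-th root of the expectation (Definition~\ref{def:box}).

\begin{theorem}\label{thm:box}
Let $k\ge2$ and let $m\ge2$ be even. For every randomized NOF protocol of cost at most $c$ on $X_1\times\dots\times X_k$ and every real function $\psi$ on this set,
\[
\left|\E_x[\acc(x)\,\psi(x)]\right|\le 2^{c/m}\,\|\psi\|_{2m}.
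\]
\end{theorem}

The classical bound of Babai, Nisan and Szegedy \cite{BNS92,CT93,Raz00,VW08} is the same inequality with $m=1$. The gain for larger $m$ is that $c$ is divided by $m$. Taking $m\approx c$ removes the factor $2^c$, so $\|\psi\|_{2m}$ no longer has to be exponentially small. The reason for the gain is simple. A grid has $m^k$ points, but a player has only $m^{k-1}$ different views of it, so one bit from her serves $m$ points at once.

Box norms of higher order are not new \cite{Hat09,DKK16}. Their two-dimensional case, the grid norms, was brought into NOF communication by Kelley, Lovett and Meka \cite{KLM24}, and is also used in \cite{WWY26}. Those works apply the norms to the sets cut out by individual players and run a density increment. We apply a $k$-dimensional norm to the test function, and show that its $m$-th power is subadditive along the protocol tree. No regularity decomposition is needed.

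\subsubsection{Applications of Our Main Theorem}

\paragraph{Distributions with small moments.}
Any distribution whose Fourier coefficients decay quickly is hard to tell from uniform after lifting. Write $\chi_S(u)=\prod_{j\in S}u_j$.

\begin{corollary}\label{cor:dist}
Let $\mu$ be a distribution on $\{\pm1\}^N$ with $|\E_\mu\chi_S|\le(|S|/t)^{|S|}$ for every nonempty $S$. If \eqref{eq:range} holds and $1\le c\le t/100$, then the fiber $h$ of every protocol of cost at most $c$ satisfies
\[
\left|\E_{u\sim\mu}h(u)-\E_{u\sim\{\pm1\}^N}h(u)\right|\le 100c/t .
\]
\end{corollary}

\begin{proof}
The difference equals $\sum_{S\ne\emptyset}\widehat h(S)\,\E_\mu\chi_S$. By Theorem~\ref{thm:main}, its absolute value is at most $\sum_{\ell\ge1}(50c/t)^\ell\le100c/t$.
\end{proof}

\paragraph{Quantum vs.\ randomized separation.}
Let $\RNOF$ and $\QNOF$ denote bounded-error randomized and quantum NOF complexity. Lifting the Forrelation problem of Aaronson and Ambainis \cite{AA18} gives the following.

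\begin{theorem}\label{thm:sep}
For all sufficiently large $n$ there are explicit partial Boolean functions $F$, with $n$ bits on each forehead, that have the following properties.
\begin{enumerate}
\item For three players and any fixed $\varepsilon>0$,
\[
\QNOF(F)=O_\varepsilon(\log n)\qquad\text{and}\qquad\RNOF(F)=\Omega_\varepsilon\big(n^{1/2-\varepsilon}\big).
\]
\item For $k$ players with $4\le k\le\frac14\log n$, and with absolute constants,
\[
\QNOF(F)=O(\log n)\qquad\text{and}\qquad\RNOF(F)=\Omega\left((n/\log^2n)^{1/(k-1)}\right).
\]
\end{enumerate}
The quantum protocols use no prior entanglement, and only two players speak.
\end{theorem}

For three players this raises the exponent of \cite{WWY26} from $1/32$ to $1/2-\varepsilon$, which also exceeds the exponent $1/3$ proved in \cite{YZ26} for one-way protocols. For $k=o(\log n/\log\log n)$ the gap is superpolynomial. This is within a $\log\log n$ factor of $\log n$ players, the point at which the known methods stop giving strong NOF lower bounds for explicit functions. On the quantum side, the protocol of \cite{WWY26} needs only one clean qubit, and we make no such claim for ours.

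\paragraph{What is not proved.}
Theorem~\ref{thm:main} lifts one family of lower bounds. It does not lift every two-party lower bound, so it does not settle the conjectures of \cite{YZ25a} as stated. It also does not improve the $\Omega(\sqrt n)$ randomized bound for set disjointness \cite{She14}.

\section{Preliminaries}

\paragraph{Communication complexity.}
Let $X=X_1\times\dots\times X_k$ be a product of finite sets. All expectations over these sets are uniform. In a deterministic NOF protocol the players write bits on a blackboard. The bits written so far determine who speaks next, and the bit written by player $i$ does not depend on $x_i$. The transcript determines the output, and the cost is the maximum length of a transcript. A randomized protocol is a distribution over deterministic ones. Bounded error means error at most $1/3$ on every input on which the function is defined.

\begin{definition}
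A set $C\subseteq X$ is a \emph{cylinder in direction $i$} if membership in $C$ does not depend on $x_i$. A \emph{cylinder intersection} is a set $C_1\cap\dots\cap C_k$ in which $C_i$ is a cylinder in direction $i$.
\end{definition}

The inputs that reach a given node of a deterministic protocol form a cylinder intersection.

\paragraph{Box norms.}
A random \emph{grid of order $m$} consists of independent uniform elements $x_i^1,\dots,x_i^m\in X_i$ for every $i\in[k]$. For $p\in[m]^k$, its $p$-th point is $x^p=(x_1^{p_1},\dots,x_k^{p_k})$.

\begin{definition}\label{def:box}
For even $m\ge2$ and $\psi:X\to\mathbb R$, let
\[
\|\psi\|_m=\Big(\E\prod_{p\in[m]^k}\psi(x^p)\Big)^{1/m^k}.
\]
\end{definition}

The next fact is the standard Gowers--Cauchy--Schwarz inequality for even orders; see \cite{Hat09,DKK16}. We include the short proof.

\begin{fact}\label{fact:holder}
Let $k\ge1$ and let $m\ge2$ be even. The expectation in Definition~\ref{def:box} is nonnegative, and any real functions $(\psi_p)_{p\in[m]^k}$ satisfy
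\begin{equation}\label{eq:holder}
\Big|\E\prod_p\psi_p(x^p)\Big|\le\prod_p\|\psi_p\|_m .
\end{equation}
Consequently $|\E\psi|\le\|\psi\|_m$ and $\|\psi+\phi\|_m\le\|\psi\|_m+\|\phi\|_m$.
\end{fact}

\begin{proof}
For $a\in[m]$ let $A_a=\E_{x_1^a}\prod_{p:\,p_1=a}\psi_p(x^p)$, a function of the samples in coordinates $2,\dots,k$. The left side of \eqref{eq:holder} is $|\E\prod_aA_a|$, which is at most $\prod_a(\E A_a^m)^{1/m}$ by H\"older's inequality. The nonnegative number $\E A_a^m$ is again an expectation over the grid, with $\psi_p$ replaced by $\psi_{(a,p_2,\dots,p_k)}$. This shows nonnegativity when all the functions are equal. Repeating the step in coordinates $2,\dots,k$ proves \eqref{eq:holder}.

For the first consequence, take all the functions but one to be $1$. For the second, expand $\|\psi+\phi\|_m^{m^k}$ and apply \eqref{eq:holder} to each term.
\end{proof}

\paragraph{Fourier coefficients of a fiber.}
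In Definition~\ref{def:gadget}, fix any $z\ne0$. Then $x_1z$ and $x_2z$ are independent and uniform. The map $\gamma\mapsto(v\mapsto\Tr(\gamma v))$ is $\F_2$-linear and injective, so the bits $[x_1z]_{j,s}$ and $[x_2z]_{j,s}$ are independent and uniform too. Hence $g(x)$ is uniform on $\{\pm1\}^N$, and
\begin{equation}\label{eq:fiber}
\widehat h(S)=\E_x\big[\acc(x)\,\chi_S(g(x))\big].
\end{equation}

\section{A Lifting Theorem for the General NOF Model}\label{sec:lifting}

The proof has two parts. Theorem~\ref{thm:box} removes the protocol, and the following lemma bounds the box norm of a homogeneous polynomial composed with the gadget.

\begin{lemma}\label{lem:gadget}
Let $M\ge2$ be even and let $1\le\ell\le N$, with $\ell\,b^2M^{k-1}\le n$. Let $\psi=\sum_{|S|=\ell}\sigma_S\chi_S$, where $|\sigma_S|\le1$ for all $S$. Then
\[
\|\psi\circ g\|_M\le4M^\ell .
\]
If $M=4$, then also $\|\psi\circ g\|_M\le4n^{-\ell}$.
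\end{lemma}

\noindent Theorem~\ref{thm:box} is proved in Section~\ref{sec:box} and Lemma~\ref{lem:gadget} in Section~\ref{sec:gadget}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\ell$. Let $\sigma_S$ be the sign of $\widehat h(S)$, and let $\psi=\sum_{|S|=\ell}\sigma_S\chi_S$. By \eqref{eq:fiber} and Theorem~\ref{thm:box}, for every even $m\ge2$,
\[
L_\ell(h)=\E_x\big[\acc(x)\,\psi(g(x))\big]\le2^{c/m}\,\|\psi\circ g\|_{2m}.
\]

Suppose first that $\ell\le c$. Take $m=2\lceil c/\ell\rceil$ and $M=2m\le8c/\ell$. Then $\ell M^{k-1}\le(8c)^{k-1}$, so Lemma~\ref{lem:gadget} applies by \eqref{eq:range}. We obtain
\[
L_\ell(h)\le2^{\ell/2}\cdot4\cdot(8c/\ell)^\ell\le(50c/\ell)^\ell .
\]

Suppose next that $\ell>c$. Take $m=2$ and $M=4$. Then $\ell M^{k-1}\le4^{k-1}N$, so the lemma applies again. Its second bound gives
\[
L_\ell(h)\le2^{c/2}\cdot4\cdot n^{-\ell}\le(6/n)^\ell\le(50c/\ell)^\ell,
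\]
because $\ell\le n$ and $c\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}\label{sec:box}

When a function is split in two, the triangle inequality bounds its norm by the sum of the two norms. If the split is made by one player, the same holds for the $m$-th powers of the norms. This is the key step.

\begin{lemma}\label{lem:split}
Let $k\ge2$ and let $m\ge2$ be even. Let $X=C_0\cup C_1$ be a partition into two cylinders in the same direction. Then every $\phi:X\to\mathbb R$ satisfies
\[
\|\phi\|_m^m\le\|\phi\one_{C_0}\|_m^m+\|\phi\one_{C_1}\|_m^m .
\]
\end{lemma}

\begin{proof}
By symmetry, assume that the direction is $1$. Then $C_0$ and $C_1$ may be viewed as a partition of $Y=X_2\times\dots\times X_k$. For a tuple $\bx=(x_1^1,\dots,x_1^m)$, define $\Phi_\bx:Y\to\mathbb R$ by
\[
\Phi_\bx(y)=\prod_{a=1}^m\phi(x_1^a,y).
\]
Put $q=m^{k-1}$. Conditioning on $\bx$ in Definition~\ref{def:box} gives $\|\phi\|_m^{m^k}=\E_\bx\|\Phi_\bx\|_m^{q}$, where the norm on the right is the box norm on $Y$. Thus
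\begin{equation}\label{eq:mixed}
\|\phi\|_m^m=\big(\E_\bx\|\Phi_\bx\|_m^{q}\big)^{1/q}.
\end{equation}
For $e\in\{0,1\}$, replacing $\phi$ by $\phi\one_{C_e}$ replaces $\Phi_\bx$ by $\Phi_\bx\one_{C_e}$, because $C_e$ does not depend on $x_1$. By Fact~\ref{fact:holder}, for every $\bx$,
\[
\|\Phi_\bx\|_m\le\|\Phi_\bx\one_{C_0}\|_m+\|\Phi_\bx\one_{C_1}\|_m .
\]
Take the $L^q$ norm over $\bx$ and use Minkowski's inequality. By \eqref{eq:mixed}, the three resulting terms are the three terms in the lemma.
\end{proof}

At a leaf we remove the cylinder intersection, at the price of doubling the order of the grid.

\begin{lemma}\label{lem:leaf}
Every cylinder intersection $C$ and every even $m\ge2$ satisfy $\|\psi\one_C\|_m\le\|\psi\|_{2m}$.
\end{lemma}

\begin{proof}
Write $C=C_1\cap\dots\cap C_k$. Regard a grid of order $m$ as one point of $X_1^m\times\dots\times X_k^m$. On this larger product, let $\Psi=\prod_p\psi(x^p)$, and let $D_i$ be the set of grids all of whose points lie in $C_i$. The set $D_i$ is a cylinder in direction $i$, and
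\[
\|\psi\one_C\|_m^{m^k}=\E\big[\Psi\,\one_{D_1}\cdots\one_{D_k}\big].
\]
Apply \eqref{eq:holder} with order $2$ on the larger product. Place $\Psi$ at position $(1,\dots,1)$. Place $\one_{D_i}$ at the position that has a $2$ in coordinate $i$ only, where it takes the same value as at $(1,\dots,1)$. Place the constant $1$ everywhere else. This bounds the last expectation by $\|\Psi\|_2$.

Finally, two independent $m$-tuples in each coordinate form a grid of order $2m$. Hence $\|\Psi\|_2^{2^k}=\|\psi\|_{2m}^{(2m)^k}$, that is, $\|\Psi\|_2=\|\psi\|_{2m}^{m^k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
By averaging, we may assume that the protocol is deterministic. Let $\phi=\acc\cdot\psi$, and let $R_v$ be the set of inputs that reach the node $v$. If player $i$ speaks at $v$, her next bit partitions $X$ into two cylinders in direction $i$. So Lemma~\ref{lem:split} applies to $\phi\one_{R_v}$ and bounds $\|\phi\one_{R_v}\|_m^m$ by the sum of the same quantity over the children of $v$. By induction down the tree,
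\[
|\E\phi|^m\le\|\phi\|_m^m\le\sum_{\text{leaves }v}\|\phi\one_{R_v}\|_m^m=\sum_{\text{accepting leaves }v}\|\psi\one_{R_v}\|_m^m\le2^c\,\|\psi\|_{2m}^m .
\]
The last step uses Lemma~\ref{lem:leaf}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gadget}}\label{sec:gadget}

Let $\lambda=1/M$ for the first bound, and let $\lambda=n$ for the second bound, where $M=4$. In both cases we must show that $\|\psi\circ g\|_M\le4\lambda^{-\ell}$. Put
\[
T=\ell\,b\,M^{k-1},
\]
so that $Tb\le n$ by hypothesis. Note also that $M^2\le M^{k-1}\le n$ and $2^b\ge n^{40}$.

Consider a random grid of order $M$. We index its points by $p=(\alpha,\beta,d)$, where $\alpha,\beta\in[M]$ and $d=(d_3,\dots,d_k)\in[M]^{k-2}$, and we write $z_d=x_3^{d_3}\cdots x_k^{d_k}$. Superscripts on the $x_i$ are indices of samples, not powers. We call the $M^2$ points with a given $d$ a \emph{slice}.

The plan is to show that the slices behave like independent two-party grids. This fails when the $z_d$ satisfy a short linear relation, and such failures are too likely to be discarded. We therefore charge each failure to one sample, which spoils only a $1/M$ fraction of the grid.

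\paragraph{Step 1: good and bad samples.}
Let $V=\{3,\dots,k\}\times[M]$, in any fixed order. Give $v=(i,a)\in V$ a formal variable $Y_v$, whose value is the sample $x_i^a$. A \emph{term} is an expression $\omega_{j,s}\prod_{v\in I}Y_v$, where $j\in[N]$, $s\in[b]$, and the possibly empty set $I\subseteq V$ has at most one element with each first coordinate. A \emph{sparse polynomial} is a sum of at least one and at most $T$ distinct terms. The number of terms is at most
\[
Nb\,(M+1)^{k-2}\le n\,M^{2(k-2)}\le n^3/4,
\]
so there are at most $n^{3T}$ sparse polynomials.

Reveal the samples in order. Call $v$ \emph{bad} if some sparse polynomial vanishes, contains $Y_v$, and otherwise contains only variables of earlier good samples. Call $v$ \emph{good} if it is not bad. Then:
\begin{equation}\label{eq:nonzero}
\text{no sparse polynomial in the variables of good samples vanishes.}
\end{equation}
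Indeed, if such a polynomial contains a variable and vanishes, its last variable is bad. If it contains no variable, it is a nonempty sum of distinct elements $\omega_{j,s}$, which is nonzero.

Fix the samples before $v$. A polynomial that could make $v$ bad has the form $Y_vP_1+P_0$, where $P_0$ and $P_1$ involve only earlier good samples and $P_1$ is sparse. By \eqref{eq:nonzero}, applied to the samples revealed so far, $P_1$ has a nonzero value. So the polynomial vanishes for at most one value of $Y_v$, and $v$ is bad with conditional probability at most
\[
\frac{n^{3T}}{2^n-1}\le2^{-2T}.
\]
Here we used $3T\log n+2T\le Tb/8\le n-1$. If $\nu$ is the number of bad samples, it follows that
\begin{equation}\label{eq:bad}
\E\,2^{2T\nu}\le2^{|V|}\le2^{M^k}.
\end{equation}
Call the slice $d$ \emph{good} if all of $(3,d_3),\dots,(k,d_k)$ are good, and bad otherwise. The number $B$ of grid points in bad slices is at most $\nu M^{k-1}$.

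\paragraph{Step 2: one monomial.}
Fix the samples in coordinates $3,\dots,k$. Write $\bx_1=(x_1^\alpha)_\alpha$ and $\bx_2=(x_2^\beta)_\beta$ for the remaining ones. Expanding the product gives
\begin{equation}\label{eq:expand}
\E_{\bx_1,\bx_2}\prod_p\psi(g(x^p))\le\sum_{(S_p)}\Big|\E_{\bx_1,\bx_2}\prod_p\chi_{S_p}(g(x^p))\Big|,
\end{equation}
where the sum is over all ways to assign an $\ell$-element set $S_p\subseteq[N]$ to each grid point. Fix one assignment. For each slice $d$ and each $j\in[N]$, let $E_{d,j}\in\F_2^{M\times M}$ have a $1$ at $(\alpha,\beta)$ exactly when $j\in S_{(\alpha,\beta,d)}$. Then $\prod_p\chi_{S_p}(g(x^p))=(-1)^{Q(\bx_1,\bx_2)+L(\bx_2)}$, where $L$ is $\F_2$-linear and
\[
Q(\bx_1,\bx_2)=\sum_{d,j}\;\sum_{s=1}^b\;\sum_{\alpha,\beta}E_{d,j}(\alpha,\beta)\,[x_1^\alpha z_d]_{j,s}\,[x_2^\beta z_d]_{j,s}
\]
is $\F_2$-bilinear. Averaging over $\bx_2$ leaves the indicator of the affine condition $Q(\bx_1,\cdot)=L$. So the expectation is either $0$ or $2^{-\rank\,Q}$.

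Split $Q=Q_{\rm good}+Q_{\rm bad}$ according to the slice. The form $Q_{\rm bad}$ is a sum of at most $b\ell B$ forms of rank one.

Now consider $Q_{\rm good}$, and fix $\alpha$. Row $\alpha$ of $E_{d,j}$ is nonzero for at most $\ell M^{k-1}$ pairs $(d,j)$. So $Q_{\rm good}$ involves at most $T$ of the functionals $x_1^\alpha\mapsto\Tr(\omega_{j,s}z_dx_1^\alpha)$. A linear dependence among them would make a sum of at most $T$ elements $\omega_{j,s}z_d$, with $d$ good and distinct triples $(d,j,s)$, equal to zero. This contradicts \eqref{eq:nonzero}. Functionals with different $\alpha$ act on different variables, so all the functionals of $\bx_1$ that occur in $Q_{\rm good}$ are linearly independent. The same holds for $\bx_2$. In these coordinates $Q_{\rm good}$ is block diagonal, with $b$ copies of each $E_{d,j}$ after its zero rows and columns are deleted. Therefore
\[
\rank\,Q\ge b\sum_{d\text{ good}}\sum_j\rank\,E_{d,j}-b\ell B,
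\]
and
\begin{equation}\label{eq:monomial}
\Big|\E_{\bx_1,\bx_2}\prod_p\chi_{S_p}(g(x^p))\Big|\le2^{b\ell B}\prod_{d\text{ good}}\;\prod_{j\in[N]}2^{-b\,\rank\,E_{d,j}} .
\end{equation}

\paragraph{Step 3: a weight enumerator.}
Let $|E|$ be the number of ones in a binary matrix $E$, and put
\[
W=\sum_{E\in\F_2^{M\times M}}\lambda^{|E|}\,2^{-b\,\rank\,E}.
\]
The zero matrix contributes $1$. We claim that $W\le1+1/(2n)$, and hence that $W^N\le2$.

Suppose that $\lambda=1/M$. A matrix of rank $\rho\ge1$ has $\rho$ rows and $\rho$ columns that meet in an invertible submatrix, and the entries in these rows and columns determine the matrix. There are at most $M^{2\rho}$ choices of rows and columns, and they contain at most $2\rho M$ entries. Since $\lambda\le1$, ignoring the ones outside them can only increase $\lambda^{|E|}$. So
\[
\sum_{\rank\,E=\rho}\lambda^{|E|}\le M^{2\rho}(1+1/M)^{2\rho M}\le(8n)^\rho ,
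\]
and $W-1\le\sum_{\rho\ge1}(8n^{-39})^\rho\le1/(2n)$.

Suppose instead that $M=4$ and $\lambda=n$. Then $W-1\le2^{-b}(1+n)^{16}\le n^{-8}\le1/(2n)$.

\paragraph{Step 4: summing up.}
We sum \eqref{eq:monomial} over all assignments. There are at most $N^{\ell B}$ choices for the sets in the bad slices. In a good slice $d$, the matrices $(E_{d,j})_{j\in[N]}$ determine the sets, and $\sum_j|E_{d,j}|=\ell M^2$. So the sum of $\prod_j2^{-b\,\rank\,E_{d,j}}$ over the choices in this slice is at most $\lambda^{-\ell M^2}W^N\le2\lambda^{-\ell M^2}$. The good slices contain $M^k-B$ points in total. Thus \eqref{eq:expand} is at most
\[
(N2^b)^{\ell B}\cdot2^{M^{k-2}}\lambda^{-\ell(M^k-B)}\le2^{M^k}\lambda^{-\ell M^k}(N\lambda2^b)^{\ell B}\le2^{M^k}\lambda^{-\ell M^k}\,2^{2T\nu}.
\]
The last step uses $N\lambda\le n^2\le2^b$ and $b\ell B\le T\nu$. Averaging over coordinates $3,\dots,k$ and applying \eqref{eq:bad} gives
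\[
\|\psi\circ g\|_M^{M^k}\le4^{M^k}\lambda^{-\ell M^k}.
\]
This proves Lemma~\ref{lem:gadget}. \qed

\section{Separating Quantum and Randomized NOF Communication}

Let $K$ be a power of two, let $r\ge2$, and let $N=rK$. Let $H$ be the $K\times K$ Hadamard matrix, normalized to be orthogonal. It is symmetric and has entries $\pm1/\sqrt K$. Write $u\in\{\pm1\}^N$ as $(u^{(1)},\dots,u^{(r)})$, with each $u^{(a)}\in\{\pm1\}^K$.

\begin{definition}[$r$-fold Forrelation \cite{AA18}]
Let $D_a=\mathrm{diag}(u^{(a)})$, let $e$ be the unit vector with all entries $1/\sqrt K$, and put
\[
\forr(u)=e^{\mathsf T}D_1HD_2H\cdots HD_r\,e\in[-1,1].
\]
Let $\delta=\frac12(2/\pi)^{r-1}$. The partial function $\FORR_r$ equals $1$ if $\forr(u)\ge\delta$, and equals $0$ if $|\forr(u)|\le\delta/2$.
\end{definition}

We use the hard distribution of Tal \cite{Tal20}. He analyzed it for a random orthogonal matrix. The Hadamard matrix gives a weaker bound on the moments, which is the bound that Corollary~\ref{cor:dist} needs.

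\begin{lemma}\label{lem:tal}
There is a distribution $\mu$ on $\{\pm1\}^N$ such that $\Pr_\mu[\forr(u)\ge\delta]\ge\delta$ and
\[
|\E_\mu\chi_S|\le(|S|/t)^{|S|}\quad\text{for every nonempty }S,\qquad\text{where }t=K^{\frac12-\frac1{2r}} .
\]
\end{lemma}

\noindent A full proof is given in Appendix~\ref{app:tal}.

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Take $r=\lceil1/\varepsilon\rceil+1$ if $k=3$, and $r=3$ if $k\ge4$. Let $K$ be the largest power of two with $4^{k-1}b^2\,rK\le n$. Then
\begin{equation}\label{eq:K}
K>\frac{n}{2r\,4^{k-1}b^2}.
\end{equation}
Since $k\le\frac14\log n$, this tends to infinity with $n$, uniformly in $k$. We may therefore assume that $K\ge32/\delta^3$. Set
\[
F=\FORR_r\circ g .
\]
Taking the $\omega_{j,s}$ from a polynomial basis of $\F$ makes $F$ computable in time polynomial in $n$.

\paragraph{The quantum protocol.}
We use the simulation of queries by communication from \cite{BCW98}. The first player holds a control qubit and a $K$-dimensional register in the state $e$. She applies $D_1HD_2\cdots HD_r$ to the register, controlled on the qubit, and then measures the qubit. This is the Hadamard test, and it accepts with probability $(1+\forr(g(x)))/2$.

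She applies each $H$ herself. To apply a controlled $D_a$, write $j\in[N]$ for the coordinate named by $a$ and the register. She knows $x_2z$, so she can apply the controlled phase $(-1)^{[x_2z]_{j,0}}$ and write $[x_2z]_{j,1},\dots,[x_2z]_{j,b}$ into $b$ fresh qubits. She sends everything to the second player. He knows $x_1z$, applies the controlled phase $(-1)^{\sum_{s=1}^b[x_1z]_{j,s}[x_2z]_{j,s}}$, and sends everything back. She then erases the $b$ qubits.

One test costs $O(r\log n)$ qubits, and $O(1/\delta^2)$ tests decide $F$. Thus $\QNOF(F)=O_r(\log n)$.

\paragraph{The randomized lower bound.}
Repeat an optimal protocol to reduce its error to $\delta/8$. The new protocol has cost $c=O_r(\RNOF(F))$. Let $h$ be its fiber. Since $F(x)$ depends only on $g(x)$, we have $h(u)\ge1-\delta/8$ when $\FORR_r(u)=1$, and $h(u)\le\delta/8$ when $\FORR_r(u)=0$. Lemma~\ref{lem:tal} gives
\[
\E_\mu h\ge\delta(1-\delta/8)\ge7\delta/8 .
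\]
The polynomial $\forr$ is a sum of $K^r$ distinct multilinear monomials with coefficients $\pm K^{-(r+1)/2}$. So $\E[\forr(u)^2]=1/K$ for uniform $u$, and Chebyshev's inequality gives
\[
\E_{u\sim\{\pm1\}^N}h(u)\le\frac\delta8+\frac4{\delta^2K}\le\frac\delta4 .
\]
The two expectations differ by more than $\delta/2$. In particular $c\ge1$.

Put $c_0=\frac18(n/b^2)^{1/(k-1)}$. If $c\le c_0$, then \eqref{eq:range} holds. If moreover $c\le\delta t/200$, then Corollary~\ref{cor:dist} bounds the difference by $\delta/2$, a contradiction. Hence
\[
c\ge\min\{c_0,\;\delta t/200\}.
\]

For $k=3$ we have $c_0=\Omega(\sqrt n/\log n)$ and $K=\Omega_\varepsilon(n/\log^2n)$. Since $1/(2r)<\varepsilon/2$, we get $t=\Omega_\varepsilon(n^{1/2-\varepsilon})$. This proves the first part.

For $k\ge4$ we have $r=3$, so $\delta$ is an absolute constant and $t=K^{1/3}$. Also $2c_0\ge1$, because $4^{k-1}b^2\le n$. By \eqref{eq:K},
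\[
K>\frac{(2c_0)^{k-1}}6\ge\frac{(2c_0)^3}6\ge c_0^3 .
\]
So $t\ge c_0$, and $c=\Omega(c_0)=\Omega((n/\log^2n)^{1/(k-1)})$. This proves the second part.
\end{proof}

The same function shows that Theorem~\ref{thm:box} is false for quantum protocols. That theorem was the only property of protocols used in the lower bound.

\section{Open problems}

The first problem is to pass the exponent $1/(k-1)$. Is there a three-party function with $O(\log n)$ quantum complexity and $n^{1/2+\Omega(1)}$ randomized complexity? Simply taking larger grids does not help. By \eqref{eq:mixed}, restricting one coordinate to a single value and setting the function to zero elsewhere does not increase the box norm. Doing this in every coordinate shows that
\[
\|\psi\|_m\ge2^{-kn/m^{k-1}}\max_x|\psi(x)|
\]
when each forehead holds $n$ bits. So once $m^{k-1}\ge kn$, the box norm is within a factor two of the maximum norm, and Theorem~\ref{thm:box} says nothing.

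The second problem is to extend the separation from $o(\log n/\log\log n)$ players to $\Omega(\log n)$ players.

The third is a full simulation. Theorem~\ref{thm:main} shows that a fiber has the Fourier growth of a shallow decision tree. Is it always close to the acceptance probability of a shallow randomized decision tree, for the same gadget and the same range of $k$?

\appendix
\section{Proof of Lemma~\ref{lem:tal}}\label{app:tal}

The construction and the outline of the proof are from \cite{Tal20}. Let $G^{(1)},\dots,G^{(r-1)}$ be independent standard Gaussian vectors in $\mathbb R^K$. Let $\mu$ be the distribution of $u$ defined, coordinate by coordinate, by
\[
u^{(1)}=\sgn\,G^{(1)},\qquad
u^{(a)}=\sgn(HG^{(a-1)})\cdot\sgn\,G^{(a)}\quad(1<a<r),\qquad
u^{(r)}=\sgn(HG^{(r-1)}).
\]
For $A,A'\subseteq[K]$ and a standard Gaussian vector $G$, put
\[
\Gamma(A,A')=\E\Big[\prod_{i\in A}\sgn\,G_i\prod_{i'\in A'}\sgn(HG)_{i'}\Big].
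\]
Write $S\subseteq[N]$ as $(S_1,\dots,S_r)$, with each $S_a\subseteq[K]$. By independence,
\begin{equation}\label{eq:chain}
\E_\mu\chi_S=\prod_{a=1}^{r-1}\Gamma(S_a,S_{a+1}).
\end{equation}

\paragraph{The value of $\forr$.}
Sheppard's formula gives $\Gamma(\{i\},\{i'\})=\frac2\pi\arcsin H_{ii'}$, and therefore $H_{ii'}\,\Gamma(\{i\},\{i'\})\ge2/(\pi K)$. By \eqref{eq:chain},
\[
\E_\mu\forr=\frac1K\sum_{i_1,\dots,i_r}\;\prod_{a=1}^{r-1}H_{i_ai_{a+1}}\Gamma(\{i_a\},\{i_{a+1}\})\ge\left(\frac2\pi\right)^{r-1}=2\delta .
\]
Since $\forr\le1$, we get $\Pr_\mu[\forr\ge\delta]\ge\delta$.

\paragraph{The moments.}
Let $|S|=\ell\ge1$, and put $\theta=\min\{1,\ell/\sqrt K\}$. We claim that, for $|A|,|A'|\le\ell$,
\begin{equation}\label{eq:gamma}
|\Gamma(A,A')|\le\theta^{\max\{|A|,|A'|\}} .
\end{equation}
If one of the sets is empty this is immediate, since $G$ and $HG$ each have independent symmetric coordinates.

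Otherwise, $(G_i)_{i\in A}$ and $((HG)_{i'})_{i'\in A'}$ are standard Gaussian vectors whose cross-covariance is the submatrix $H_{A,A'}$. Its operator norm is at most $1$ and at most $\sqrt{|A||A'|/K}$, so it is at most $\theta$. Rotate the two vectors according to a singular value decomposition of this submatrix. Their coordinates then fall into mutually independent pairs with correlations $\rho_i\in[0,\theta]$, together with some independent unpaired coordinates.

Expand the two products of signs in the orthonormal Hermite bases of the rotated coordinates. Two basis polynomials, one from each side, are orthogonal unless they involve only paired coordinates and have the same multi-index $\kappa$. In that case their inner product is $\prod_i\rho_i^{\kappa_i}\le\theta^{|\kappa|}$.

The first product of signs is odd in each of its $|A|$ original variables, so it has no Hermite component of degree below $|A|$. This remains true after the rotation, which preserves Hermite degree. Likewise the second product has no component of degree below $|A'|$. Both products have $L^2$ norm one. The Cauchy--Schwarz inequality now gives \eqref{eq:gamma}.

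Choose $a^*$ with $|S_{a^*}|\le\ell/r$. Charge each pair $(a,a+1)$ to its element farther from $a^*$. Every index other than $a^*$ is charged exactly once, so
\[
\sum_{a=1}^{r-1}\max\{|S_a|,|S_{a+1}|\}\ge\ell-|S_{a^*}|\ge\ell(1-1/r).
\]
Combining this with \eqref{eq:chain} and \eqref{eq:gamma}, we conclude that
\[
|\E_\mu\chi_S|\le\theta^{\ell(1-1/r)}\le\left(\frac{\ell}{\sqrt K}\right)^{\ell(1-1/r)}\le\left(\frac\ell t\right)^{\ell}.
\]
This proves Lemma~\ref{lem:tal}. \qed

\end{document}
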